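# Dynamic Minors and Disjoint Paths on Almost-Embeddable Graphs in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic data structure that answers $k$-disjoint paths queries and rooted minor queries on a fully dynamic planar graph. For every fixed pattern, the worst-case update time is $O(\log^6 n)$ and the query time is $O(\log^5 n)$. The same bounds hold on graphs of bounded genus, also with apices and vortices, and hence on all building blocks of the graph minor structure theorem. No embedding is given or maintained. As a consequence, membership in any minor-closed class of such graphs can be maintained in polylogarithmic time, for example whether deleting $k$ vertices makes the graph planar. This takes the dynamic treewidth machinery of Korhonen [Kor25] to graphs of unbounded treewidth.

Our main idea is a dynamic irrelevant vertex technique. We hide irrelevant edges so that an update brings back the edges of only $O(\log n)$ vertices, and bringing back an edge never forces us to bring back another.

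## 1 Introduction

Testing for a fixed minor and finding $k$ disjoint paths are the basic algorithmic problems of graph minor theory. A *model* of a graph $H$ in a graph $G$ assigns disjoint connected *branch sets* of $G$ to the vertices of $H$, so that adjacent vertices get adjacent branch sets. A *pattern* is a graph $H$ with a sequence $y_1,\dots,y_k$ of its vertices, not necessarily distinct. A model is *rooted* at $z_1,\dots,z_k$ if each $z_i$ lies in the branch set of $y_i$. Both problems ask for a rooted model.

The algorithm of Robertson and Seymour [RS95] has two halves. If the treewidth is small, it uses dynamic programming. If the treewidth is large, it finds and deletes an *irrelevant vertex*, one whose deletion does not change the answer.

**Static algorithms.** The irrelevant vertex technique runs in linear time on planar graphs [RRSS93] and on graphs of bounded genus [GKST25, COW26]. It runs in almost-linear time on all graphs [KPS24].

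**Dynamic treewidth.** The first half of the algorithm has been made dynamic. Improving on the subpolynomial bound of [KMN+23], Korhonen [Kor25] maintains any property expressible in counting monadic second-order logic ($\mathsf{CMSO}_2$) on graphs of bounded treewidth in amortized time $O(\log n)$. This matches the lower bound of [PD06], and has been applied to queries about long paths and detours [DPR+26]. Korhonen names the irrelevant vertex technique as a candidate for dynamization.

**Dynamic planarity.** Much less is known once large grids are allowed. Holm and Rotenberg [HR20] maintain planarity in amortized time $O(\log^3 n)$, improving on $O(\sqrt n)$ [EGIS96]. Their algorithm rests on the structure of planar embeddings. Eppstein [Epp03] maintains a given embedding in a surface, but does not decide whether a better one exists. We know of no published polylogarithmic bound for $k$-disjoint paths or rooted minors, even on planar graphs.

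**Our contribution.** Call a set $B\subseteq V(G)$ *$h$-thin* if $G$ has no model of the $h\times h$ grid in which every branch set meets $B$. Let $\mathcal G_{g,h}$ be the class of graphs $G$ that have an $h$-thin set $B$ such that $G-B$ has Euler genus at most $g$.

This class contains the graphs of Euler genus at most $g$, with up to $h^2-1$ arbitrary vertices added. It also contains the graphs of treewidth less than $h$. The definition comes from Thilikos and Wiederrecht [TW23], who showed that the apices and vortices of an almost-embeddable graph form a thin set. By the structure theorem [RS03], the graphs excluding a fixed minor are therefore clique-sums of graphs from some $\mathcal G_{g,h}$.

**Theorem 1.** *Fix $g$, $h$ and a pattern $H$ with $k$ roots. There is a deterministic data structure that stores an $n$-vertex graph $G$ and supports edge insertions and deletions under the promise that $G\in\mathcal G_{g,h}$ at all times. Given $z_1,\dots,z_k$, it decides whether $G$ has a model of $H$ rooted at $z_1,\dots,z_k$. The initialization takes $O(n\log^2 n)$ time, an update $O(\log^6 n)$ time, and a query $O(\log^5 n)$ time, all in the worst case.*

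*Moreover, the query may be any fixed shield-invariant $\mathsf{CMSO}_2$ formula $\varphi(z_1,\dots,z_k)$.*

Shield-invariance is defined in Section 4. It is a version with apices of the insulation property of Golovach, Kolliopoulos, Stamoulis and Thilikos [GKST25]. The hidden constants depend on $g$, $h$ and the query, but the exponents do not.

**Applications.** A pattern of $k$ isolated vertices with two roots each gives the following.

**Corollary 2.** *For fixed $g,h,k$, one can decide on a fully dynamic graph from $\mathcal G_{g,h}$ whether $k$ given pairs of vertices are joined by vertex-disjoint paths, in worst-case time $O(\log^6 n)$ per update and query.*

The data structure can also enforce its own promise.

**Corollary 3.** *Let $\mathcal C$ be a minor-closed class contained in some $\mathcal G_{g,h}$.*

- *A graph from $\mathcal C$ can be maintained in worst-case time $O(\log^6 n)$ per update, rejecting exactly the insertions that would leave $\mathcal C$.*
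- *For an arbitrary dynamic graph, initially edgeless, membership in $\mathcal C$ can be maintained in amortized time $O(\log^6 n)$ per update.*

For example, $\mathcal C$ may consist of the graphs that become planar, or embeddable in a fixed surface, after deleting $k$ vertices. For planarity itself, the amortized bound of [HR20] has a smaller exponent.

We do not handle arbitrary clique-sums, so the case of all minor-closed classes remains open (see Section 9).

**Our techniques.** We shrink the graph in $O(\log n)$ rounds by merging clusters with small boundary and by hiding irrelevant edges. A hidden edge is justified by a wall around it, but this wall is found after many other edges have been hidden. Our main insight is that it is nevertheless a valid justification in the whole graph (Lemma 12).

We keep the clusters well-linked, an idea that we take from [Kor25] together with its two uses in Lemma 15 and Claim 4. Shrinking by local replacement goes back to graph reduction and protrusion replacement [ACPS93, BFL+16]. Hierarchies of periodically rebuilt sparsifiers are common in dynamic algorithms; see [MPY26] for a recent worst-case example. Our two lemmas on surfaces are variants of results of Mohar [Moh92] and Thomassen [Tho97].

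**Organization.** Section 2 sketches the proof and Section 3 gives preliminaries. Section 4 contains the graph theory of hidden edges. Section 5 defines the data structure, Section 6 handles updates, and Section 7 shows that the structure can always be shrunk. Section 8 proves Theorem 1 and Corollary 3. Section 9 discusses open problems.

**AI declaration.** This paper was written by an AI system.

## 2 Outline

**Hiding edges.** We store a spanning subgraph $L$ that answers the query as $G$ does. It is divided into clusters, each with a bounded boundary and a description of constant size. A round groups the clusters into pieces of constant size and makes one move in each piece. The move either merges clusters or *cuts* a vertex off a cluster by hiding the edges between them. A cut is justified by a *shield*, which is a large wall whose inside is planar apart from a few densely attached apices. Every vertex lies in at most one shield per round.

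**Avoiding a cascade.** An update inside a shield cancels its cut. The edges that return may lie in later shields, which were checked without them. If we had to cancel those cuts too, the damage could multiply in every round.

We do not have to. Suppose that $G$ has bounded genus. Hiding shielded edges preserves the genus, so a minimum-genus embedding of $G$ is also one of $L$. In such an embedding of $L$, the central part of a shield is drawn in a disc. Since all of $G$ is drawn in the same surface, this part is a shield in $G$. In general we run this argument after deleting a minimal thin set.

**Finding moves.** If the incidence graph of the clusters has a large wall, then we find a cut. Otherwise it has small separators, but these may consist of clusters with large boundaries. Two well-linked clusters joined by many disjoint paths again contain a suitable wall. If there is no such pair, then a large region has a small boundary, and it contains a merge.

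**Vertices of high degree.** The hidden edges at one vertex may get scattered over many clusters, and all of these would be destroyed when the edges return. So clusters remember such edges as long as many clusters share them.

**Worst-case time.** We keep $O(\log n)$ versions of the structure. Version $i$ has size $2^i\operatorname{polylog} n$ and is $O(2^i)$ updates old. It is computed in the background from version $i+1$.

## 3 Preliminaries

**Conventions.** We fix $g\ge0$, $h\ge2$ and the query, and constants may depend on them. We write $\mathcal G=\mathcal G_{g,h}$ and $a=h^2$, and say *thin* for $h$-thin. Thinness is inherited by subsets and subgraphs. The Euler genus $\mathrm{eg}$ is additive over components.

In a model of a large clique, either $h^2$ branch sets meet a given set $B$ or many avoid it. Hence the graphs in $\mathcal G$ exclude a fixed minor and have $O(n)$ edges. We work in the word RAM model. Lemmas marked (★) are proved in Appendix A.

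**Walls.** Take a hexagon of the hexagonal lattice and all hexagons within $w\ge1$ steps of it. A *wall of radius $w$* is a graph homeomorphic to the union of their boundaries. The hexagons are its *bricks*, and a *subwall* is a wall formed by some of the bricks.

For a wall $W$, let $W_j$ be the concentric subwall of radius $j$. Its outer cycle is the *ring* $C_j$, and $C_0$ is the central brick. The rings are pairwise disjoint, and $C_w$ is the *perimeter*. A *rail* is a path of $W$ that crosses consecutive rings and meets each of them in a path.

Let $W$ be a wall in a graph $F$. Its *interior* is the component of $F-V(C_w)$ that contains $C_0$. Its *compass* consists of the perimeter, the interior and the edges between them. We use three elementary facts.

- **(W1)** A planar compass can be drawn in a disc with $W$ drawn as in the lattice, because $W$ is a subdivision of a 3-connected graph. Then disjoint subwalls have disjoint planar compasses, each meeting $W$ only in its subwall. Also, $C_j$ separates $C_{j-1}$ from $C_{j+1}$ in $F$.
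- **(W2)** For an absolute constant $c$, a wall of radius $cks$ contains $k^2$ subwalls of radius $s$ that lie in distinct branch sets of a model of the $k\times k$ grid. It also contains a *coarse wall* of radius $k$, whose bricks are the perimeters of subwalls of radius $s$, because such subwalls tile the lattice.
- **(W3)** For every $w$ there is $k$ such that the $k\times2k$ grid contains a wall of radius $w$ in which every brick uses a *middle edge*, that is, an edge between columns $k$ and $k+1$. To see this, draw a simple curve that crosses every brick, straighten it by a homeomorphism of the plane, and approximate the drawing in a fine grid.

**Known results.** We use the following three theorems.

**Theorem 4** ([DH08]). *A graph of treewidth $\tau$ that excludes a fixed minor contains a wall of radius $\Omega(\tau)$, for large $\tau$.*

The next one is Frederickson's division [Fre87], run with the linear-time separators of Reed and Wood [RW09].

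**Theorem 5.** *For every excluded minor there is $c$ such that the following holds for all constants $r\ge c$. Given a graph with $m\ge r$ vertices that excludes the minor, one can find in time $O(m\log m)$ at least $m/(cr)$ disjoint vertex sets $U$ with $r/c\le|U|\le r$ and $|N(U)|\le cr^{2/3}$.*

**Theorem 6** ([MSW17]). *For every $k$ there is $K$ with the following property. Let $T$ be a set of $K$ vertices such that every separation, say of order $s$, has a side containing at most $s$ vertices of $T$. Then for every $Z\subseteq T$ of size $k$, there is a model of the $k\times k$ grid in which each branch set of the first column contains a vertex of $Z$.*

This is the main theorem of [MSW17], applied to the tangle of order $\lfloor K/3\rfloor$ formed by these sides.

**Surfaces.** We need two facts about walls and genus. A *bridge* of a cycle $C$ is a chord, or a component of $F-V(C)$ with its edges to $C$.

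**Lemma 7** (★). *Let $\mathrm{eg}(F)\le g$, and take pairwise disjoint subwalls of radius $t+1\ge2$ of a wall in $F$. After discarding at most $2g$ of them, their concentric subwalls of radius $t$ have planar and pairwise disjoint compasses.*

**Lemma 8** (★). *Let $W$ be a wall of radius $w$ with a planar compass in a connected graph $F$. Let $O_j$ be the union of $C_j$ and its bridge containing $C_{j+1}$. If $1\le j\le w-g-2$ and $\mathrm{eg}(O_j)\le g$, then $\mathrm{eg}(F)=\mathrm{eg}(O_j)$.*

**Types.** Consider colored graphs with a bounded number of named vertices. The *type* of such a graph is the set of $\mathsf{CMSO}_2$ sentences that it satisfies, among those of a fixed sufficiently large quantifier rank and with bounded moduli. There are finitely many types. They compose under disjoint union and under identifying, deleting and unnaming named vertices [CE12]. So we can evaluate a fixed formula in constant time on a graph that is glued from a bounded number of graphs of known types.

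## 4 Shields

A *shield of radius $w$* in a graph $F$ is a pair $(W,A)$ with $A\subseteq V(F)$ and $|A|\le a$ such that

1. $W$ is a wall of radius $w$ in $F-A$ whose compass in $F-A$ is planar, and
2. every vertex of $A$ has a neighbor in the interior, taken in $F-A$, of every subwall of radius 1.

Compasses and interiors of a shield are always taken after deleting $A$. Its *center* is the compass of $W_1$. If $(W,A)$ is a shield, then so is $(W_j,A)$. A shield in both $F$ and a subgraph $F'$ is a shield in every graph between them.

A formula $\varphi(z_1,\dots,z_k)$ is *shield-invariant* if there is $w$ with the following property. Whenever the compass of a shield of radius $w$ avoids $z_1,\dots,z_k$, deleting any set of edges of its center does not change the truth of $\varphi$.

**Lemma 9** (★). *For every pattern $H$, having a model of $H$ rooted at $z_1,\dots,z_k$ is shield-invariant.*

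We first show that planar compasses exist.

**Lemma 10.** *There is a constant $c$ such that every wall of radius $cw$ in a graph $F\in\mathcal G$ has a subwall of radius $w$ that lies in $F-A$ and has a planar compass there, for some set $A$ with $|A|\le a$.*

*Proof.* Let $B$ be thin with $\mathrm{eg}(F-B)\le g$. We pass to a subwall three times, losing a constant factor each time. By (W2) and thinness, some subwall avoids $B$. By Lemma 7, it has a subwall whose compass in $F-B$ is planar.

In that subwall, take $h^2$ subwalls as in (W2). If each of their interiors had at least $a$ neighbors in $B$, we could choose distinct neighbors and contradict thinness. So one interior has fewer, and we let $A$ be its set of neighbors in $B$. ∎

A shield $(W,A)$ *buries* a set $E$ of edges in $F$ if it is a shield in both $F$ and $F-E$, and all ends of edges of $E$ lie in the interior of $W_1$ in $F-E-A$. The set $E$ may be empty. The next lemma says that a thin set is not needed deep inside a shield.

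**Lemma 11.** *There is a constant $w_0$ such that the following holds for all sufficiently large $w$. Suppose that a shield $(W,A)$ of radius $w$ buries $E$ in $F$. Let $B$ be thin in $F$ with $\mathrm{eg}(F-E-B)\le g$. Then $A\subseteq B$, and some $B'\subseteq B$ avoids the compass of $W_{w-w_0}$ in $F-A$ and satisfies $\mathrm{eg}(F-B')\le g$.*

*Proof.* By (W1), (W2) and thinness, some large subwall has a compass that avoids $B$. Take $2g+2$ disjoint subwalls of radius 2 in it. By Lemma 7, two of their concentric subwalls of radius 1 have disjoint compasses in $F-E-B$. A vertex of $A\setminus B$ would lie in both, so $A\subseteq B$.

Let $K_j$ be the compass of $W_j$ in $F-A$, and call $V(K_{j+g+3})\setminus V(K_j)$ the *band* at $j$. We claim that, for a large constant $w_0$, some band with $w-w_0\le j\le w-g-3$ avoids $B$.

Suppose not. Then $B$ has vertices in many bands that are pairwise far apart. Each of these vertices is joined to a ring by a path drawn in the closed disc of a single brick, which lies in or next to its band. Fix two bundles of $2k$ consecutive rails on opposite sides of $W$, crossing the outermost $w_0+2$ rings. For one bundle, the strip that it spans is disjoint from half of these bricks. Choose $k$ such bricks and the rings that their paths reach.

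Cut these rings open between the two middle rails of the bundle. Together with the bundle, they form a model of the $k\times2k$ grid. Its middle edges are the long arcs of the rings, and each has a vertex of $B$ attached by its own path. For large $k$, (W3) and (W2) now contradict thinness. This proves the claim.

Fix such a $j$ and let $B'=B\setminus V(K_j)$. Then $W_{j+g+3}$ has a planar compass in $F-B'$. Define $O_{j+1}$ in its component. This graph and all other components of $F-B'$ avoid $K_j$, so they are disjoint subgraphs of $F-E-B$. Lemma 8 gives $\mathrm{eg}(F-B')\le g$. ∎

We now fix $w\ge w_0+g+4$, large enough for Lemma 11 and for the shield-invariance of the query. We set $w^+=w+w_0+g+3$. In the following lemma, the loss from $w^+$ to $w$ does not depend on $m$.

**Lemma 12** (Lifting). *Let $L_0\in\mathcal G$ and $L_i=L_{i-1}-E_i$ for $1\le i\le m$, where each $E_i$ is buried in $L_{i-1}$ by a shield of radius $w$. Let $(W,A)$ be a shield of radius $w^+$ in $L_m$. Then $(W_w,A)$ is a shield in $L_0$, and every vertex of its compass in $L_0-A$ lies in the compass of $W$ in $L_m-A$.*

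*Proof.* Choose an inclusion-minimal set $B$ that is thin in $L_0$ and satisfies $\mathrm{eg}(L_m-B)\le g$. Let $(W^i,A^i)$ bury $E_i$.

Apply Lemma 11 for $i=m,m-1,\dots,1$. Each time, minimality forces $B'=B$. So $\mathrm{eg}(L_{i-1}-B)\le g$, and $B$ contains $A^i$ and avoids the compass of $W^i_{w-w_0}$. In particular, no edge of $E_i$ has an end in $B$, and the ends of these edges remain connected in $L_i-B$.

Next apply Lemma 8 to $W^i_{w-w_0}$ in $L_{i-1}-B$, with $j=2$. Since $O_2$ avoids $E_i$, deleting $E_i$ does not change the genus of the component. We conclude that the components of $L_0-B$ and $L_m-B$ have the same vertex sets and the same Euler genera.

Now apply Lemma 11 to $(W,A)$ in $L_m$, with $E=\emptyset$. It shows that $A\subseteq B$ and that $B$ avoids the compass of $W_{w+g+3}$ in $L_m-A$. Define $O_{w+1}$ in the component of $L_m-B$ that contains this wall.

Embed the corresponding component of $L_0-B$ in a surface of minimum Euler genus. By Lemma 8 this is also a minimum-genus embedding of $O_{w+1}$, so all faces of $O_{w+1}$ are open discs. The wall $W_w$ lies in one of them. Collapsing the complement of this face to a point gives a drawing in the sphere of $W_{w+1}$ with its perimeter contracted. That graph is a subdivision of a 3-connected graph, so its drawing is the standard one. Hence $C_w$ bounds a closed disc $\Delta$ that contains $W_w$ and avoids $C_{w+1}$.

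The compass of $W_w$ in $L_0-B$ lies in $\Delta$, so it is planar. Every vertex in $\Delta$ is connected to $C_w$ in $L_m-B$, and a shortest connecting path stays in $\Delta$. So every such vertex lies in the interior of $W_{w+1}$ in $L_m-A$. Therefore it has no neighbor in $B\setminus A$ in $L_m$. It has none in $L_0$ either, because no deleted edge has an end in $B$. Thus $W_w$ has the same compass in $L_0-A$ as in $L_0-B$.

Finally, the second condition on shields is inherited from $L_m$. ∎

## 5 The data structure

Let $\hat G$ be the graph obtained from $G$ by subdividing every edge once. It has *original vertices* and *midpoints*, and we call its edges *arcs*. A thin set of $G$ is thin in $\hat G$, so $\hat G\in\mathcal G$. We use constants $\eta$, $r$ and $d$, which are fixed in Sections 7 and 8. A *state* for $G$ consists of cuts, a forest and records.

**Cuts.** There is a list of *cuts* $(x_1,E_1),\dots,(x_m,E_m)$ in order of creation. The *pivot* $x_i$ is an original vertex, and $E_i$ is a set of arcs at $x_i$. These sets are disjoint. Their arcs are *hidden* and all other arcs are *visible*. We put $L_i=\hat G-(E_1\cup\dots\cup E_i)$ and $L=L_m$. The list is used only in the analysis.

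**The forest.** There is a rooted forest whose leaves are the vertices of $\hat G$ and whose nodes have at most $r$ children. We also write $X$ for the set of leaves below a node $X$. Every node that is not an original vertex is a *cluster*. The roots form the *front*, and an original vertex in the front is *active*.

The *arcs of* a cluster $X$ are the arcs whose midpoint is in $X$. When $X$ is created, each of them is declared *inner*, *forgotten* or *open*. The open arcs are grouped into *ports*. Port $v$ holds the visible open arcs at the original vertex $v$, and the *ghost port* $\tilde v$ holds the hidden ones.

The graph $\Gamma(X)$ has the set $X$ and the ports as its vertices. Its edges are the inner arcs and the open arcs, where an open arc joins its midpoint to its port. We call $X$ *well-linked* if any two disjoint sets of ports of the same size $s$ are joined by $s$ disjoint paths of $\Gamma(X)$ whose inner vertices lie in $X$.

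**Records.** Every node keeps a list of pivots and links to all parents it has ever had. Nodes removed from the forest stay in memory. A pivot is *recorded for* a vertex $u$ if it is on the list of a present or removed node containing $u$. These are exactly the nodes reachable from $u$ by links.

Every original vertex $v$ also has a *forget list*. Each cluster with a forgotten arc at $v$ is on this list or is an ancestor of a cluster on it.

**Invariants.** The *age* $\rho$ of a state is the number of rounds (Section 8) it has gone through. We maintain the following.

- **(I1)** If an original vertex $v$ lies in a cluster $X$, then all visible arcs at $v$ are arcs of $X$. The inner arcs of $X$ are exactly the visible arcs at such vertices. Forgotten arcs are hidden.
- **(I2)** Every cluster $X$ has at most $\eta$ ports and is well-linked. Every component of $L[X]$ is adjacent to every port in $\Gamma(X)$.
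- **(I3)** Every $E_i$ is buried in $L_{i-1}$ by a shield of radius $w$ that is also a shield in $\hat G$. The pivot $x_i$ is recorded for every original vertex of its compass in $\hat G$.
- **(I4)** Every vertex of $\hat G$ lies in at most $2\rho+1$ present or removed nodes, and at most $\rho$ pivots are recorded for it. Every forget list has length at most $(d+1)\rho$.

By (I1), every port of a front cluster is a ghost port or an active vertex. The *trivial state* has no cuts, and its forest consists of the leaves. It satisfies the invariants with age 0.

**Representation.** A cluster stores its children, its parent, the ports it had at creation, and the type that $\Gamma(X)$ had then. Later, hiding and restoring arcs only renames or identifies these ports.

We track this with time stamps. Each vertex $v$ stores when its arcs were last restored. A stored port carries its creation time if it was a ghost port, and 0 otherwise. For each vertex $v$ underlying one of its ports, a cluster also stores when all its arcs at $v$ were last hidden at once. When a cluster is removed, it passes these last stamps to its children, which keep the maximum. A stored port of a front cluster is now a ghost port exactly if one of its two stamps is later than the last restoration of $v$.

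All data are held in persistent balanced search trees [DSST89]. Thus an access costs $O(\log n)$ time and old states remain readable.

## 6 Inserting and deleting edges

We call an original vertex *exposed* if it is active, has no hidden arcs, and lies in none of the compasses in (I3).

**Lemma 13.** *In a state of age $O(\log n)$, we can expose a vertex, insert an edge or delete an edge in time $O(\log^4 n)$. This preserves the invariants and the age, and adds $O(\log^3 n)$ nodes to the front.*

*Proof.* To *dissolve* a cluster, we remove it and its ancestors from the forest, from the top down.

To *restore* a vertex $v$, we dissolve all proper ancestors of $v$ and all clusters on its forget list. We then empty the list and drop all cuts with pivot $v$. By (I4) this removes $O(\log^2 n)$ clusters.

In the remaining clusters all arcs at $v$ are open, so (I1) holds. A ghost port $\tilde v$ is renamed to $v$ or identified with $v$, which preserves (I2). For each remaining cut, the graph $L_{i-1}$ can only gain arcs. Its shield is a shield in both $\hat G$ and the old $L_i$, hence in all graphs between them. So (I3) holds.

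To expose $u$, we restore $u$ and the $O(\log n)$ pivots recorded for $u$. By (I3), no remaining compass contains $u$.

To insert or delete an edge $uv$, we first expose $u$ and $v$. For an insertion, we add the midpoint as a new root with two ports. For a deletion, we dissolve the proper ancestors of the midpoint and delete it. The midpoint has no neighbor in a remaining compass, so no shield is affected. ∎

## 7 Merging and cutting

A set $Q$ of front nodes is *closed* if, with every active vertex $v$, it contains all front clusters that have the port $v$. We write $V(Q)$ for the union of its nodes. The *ports of $Q$* are the ports of its clusters other than its own active vertices. Gluing the graphs of its clusters and its active vertices gives a graph $\Gamma(Q)$, and well-linkedness of $Q$ is defined as for clusters. We call $Q$ *clean* if it is closed and has no ghost port $\tilde v$ with $v\in V(Q)$.

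### 7.1 The moves

To *forget* some ghost ports of a front cluster, we give it a new parent in which their arcs are forgotten. We put this parent on the corresponding forget lists. Forgetting preserves (I1)–(I3). A closed set $Q$ may admit two further moves.

**Merge.** Let $M\subseteq Q$ be nonempty and closed, and not a single cluster. Suppose that $\Gamma(M)$ satisfies the conditions of (I2). We give the nodes of $M$ a common parent, whose graph is $\Gamma(M)$.

**Cut.** Let $x\in Q$ be an active vertex, let $X\in Q$ be a cluster with port $x$, and let $E$ be the arcs of this port. Suppose that $E$ is buried in $L$ by a shield of radius $w^+$ whose compass lies in $V(Q)$. We add the cut $(x,E)$, forget the resulting ghost port of $X$, and put $x$ on the pivot list of every node of $Q$.

We measure the front by
$$\Phi=2\cdot\#\{\text{active vertices}\}+\sum_{\text{front clusters }X}\bigl(1+\#\{\text{ports of }X\}\bigr).$$
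This is proportional to the number of front nodes.

**Lemma 14.** *Merges and cuts preserve (I1)–(I3) and decrease $\Phi$. For a closed set of at most $r$ nodes, we can find and perform a move, if one exists, in time $O(\log n)$.*

*Proof.* The only claim that is not immediate is (I3) for a new cut. Let $(W,A)$ be its shield. By Lemma 12, $(W_w,A)$ is a shield in $\hat G$ whose compass lies in $V(Q)$. It buries $E$ in $L$, and $x$ is recorded for every vertex of $V(Q)$.

All neighbors of $V(Q)$ in $L$ appear in $\Gamma(Q)$. So the condition for each of the boundedly many candidate moves is a fixed $\mathsf{CMSO}_2$ property of $\Gamma(Q)$, and we decide it from the stored types. ∎

### 7.2 A move always exists

Well-linkedness ensures that minimum separators need not enter clusters.

**Lemma 15.** *Glue the graphs of some front clusters, and delete all ports outside a set $P$ of active vertices and ghost ports. For $S,T\subseteq P$, there is a set $Z\subseteq P$ that meets all $S$–$T$ paths and whose size is the maximum number of disjoint $S$–$T$ paths.*

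*Proof.* Consider the graph on $P$ in which the ports of each cluster form a clique. By Menger's theorem it has a separator $Z$ and $|Z|$ disjoint $S$–$T$ paths. After shortcutting, each path uses at most one edge of each clique.

Orient the paths from $S$ to $T$, and assign each of their edges to a cluster. In each cluster, replace the assigned edges by disjoint paths from their tails to their heads. All in-degrees and out-degrees remain at most 1, with the same sources and sinks. So the glued graph has $|Z|$ disjoint $S$–$T$ paths. ∎

**Lemma 16.** *There are constants $\eta$ and $\Lambda$ such that every clean set $Q$ with $p$ ports and at least $\Lambda(p+1)^{4/3}$ nodes admits a merge or a cut.*

*Proof.* Suppose that $Q$ admits neither. Let $J$ be the bipartite graph that has the clusters of $Q$ on one side. On the other side it has the active vertices of $Q$ and the vertices underlying the ports of $Q$. A cluster is adjacent to $v$ if it has a port $v$ or $\tilde v$.

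Since $Q$ is clean, contracting one component of each cluster shows that $J$ is a minor of $\hat G$. Also, the edges of $J$ inside $Q$ come from visible arcs. For $U\subseteq Q$, let $N(U)$ be the neighborhood in $J$. Call a cycle *long* if it contains midpoints from more than $a$ front clusters.

The constants $t$, $b_0$ and $K$ in the first three claims do not depend on $\eta$.

**Claim 1.** *There is a constant $t$ with the following property. Let $U\subseteq Q$ and $|N(U)|\le b$. Call a subwall* good *if it lies in $L[V(U)]$ and all its bricks are long. Then $\hat G$ has no wall of radius at least $t\sqrt{b+1}$ in which every family of disjoint subwalls has at most $b$ members that are not good.*

*Proof.* Let $s_0=1$. Choose $s_{i+1}$ so that a wall of radius $s_{i+1}$ contains a coarse wall of radius $w^+$ built from subwalls of radius $s_i$.

Suppose that a wall as in the claim exists, with $t$ large. Lemma 10 and (W2) give a set $A$ of size at most $a$ and more than $(2a+1)b$ good subwalls of radius $s_{a+1}$ with disjoint planar compasses in $L-A$.

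We first find such a compass inside $V(U)$. If a compass leaves $V(U)$, then its interior contains a vertex from $N(U)$, or a port of a cluster from $N(U)$. Suppose that one cluster of $N(U)$ had ports in $2a+2$ of the interiors. By well-linkedness, two of them would be joined by a path through this cluster that avoids $A$. The cluster is disjoint from the subwalls, so two compasses would intersect. Hence each node of $N(U)$ accounts for at most $2a+1$ compasses, and some compass lies in $V(U)$.

We next make the apices dense. Suppose that the current subwall has radius $s_{i+1}$, and that some $v\in A$ has no neighbor in the interior of one of its subwalls of radius $s_i$. Then we pass to that subwall and remove $v$ from $A$, which does not change its compass. This happens at most $a$ times. When it stops, the coarse wall $W$ of radius $w^+$ forms with $A$ a shield in $L$ whose compass lies in $V(U)$.

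The central brick $C_0$ of $W$ is the perimeter of a subwall of the fine wall. Let $\beta$ be the central brick of that subwall. As $\beta$ is long, it meets a cluster $X$ that contains no vertex of $A$. Take a maximal subpath of $\beta$ whose midpoints all lie in $X$. Its ends are distinct active vertices $x$ and $y$. Let $E$ be the arcs of the port $x$ of $X$.

Then $\beta-E$ is a path, and the fine wall joins it to $C_0$ without using $E$. Every component of $X$ is adjacent to $y$ and avoids $A$. So all ends of arcs of $E$ are connected to $C_0$ in $L-E-A$, and shortest connecting paths stay in the disc of $C_0$. Thus deleting $E$ disconnects nothing from $C_0$, and changes nothing outside this disc. Hence $(W,A)$ buries $E$, and $Q$ admits a cut. ∎

**Claim 2.** *There is a constant $b_0$ such that for every $\lambda\ge1$, every $U\subseteq Q$ with $|U|\ge\lambda(|N(U)|+1)^{4/3}$ has a subset $U'$ with $|U'|\ge\lambda$ and $|N(U')|\le b_0$.*

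*Proof.* Among the subsets that satisfy the inequality, choose $U'$ with $b=|N(U')|$ minimum. Suppose that $b>b_0$, for a large constant $b_0$. Let $J'=J[U'\cup N(U')]$.

Suppose first that $J'$ has treewidth less than $b/100$. Then it has a separation of order at most $b/50-1$ with at most $2b/3$ nodes of $N(U')$ strictly on either side. The two strict sides of $U'$ have fewer than $b$ neighbors, so they violate the inequality. By convexity,
$$|U'|<b/50+\lambda\bigl((0.69b)^{4/3}+(0.36b)^{4/3}\bigr)<\lambda b^{4/3},$$
a contradiction.

So $J'$ has a wall of radius $\Omega(b)$ by Theorem 4. After passing to a coarse wall, each brick contains more than $a$ clusters. Lift this wall to $\hat G$ by replacing each cluster with a path or a subdivided claw in one of its components. Every subwall that avoids the $b$ nodes of $N(U')$ is good. For large $b_0$, this contradicts Claim 1. ∎

**Claim 3.** *There is a constant $K$ with the following property. Let $U\subseteq Q$ with $|N(U)|\le b_0$, and let $X\ne Y$ be clusters in $U$. Then $L[V(U)\setminus(X\cup Y)]$ does not contain $K$ disjoint paths from ports of $X$ to ports of $Y$ that each pass through at least $a-1$ clusters.*

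*Proof.* Suppose that it does. Choose $k^2$ *main* paths, for a large constant $k$, and split the other paths into two large groups. Let $T_X$ consist of the ends at $X$ of the main paths and the first group. Let $T_Y$ consist of the ends at $Y$ of the main paths and the second group.

By well-linkedness, Theorem 6 applies to $T_X$ in $L[X\cup T_X]$ and to $T_Y$ in $L[Y\cup T_Y]$. It gives two grid models whose first columns are matched by the main paths. By the Erdős–Szekeres theorem, $k$ main paths are matched monotonically. Keeping their rows gives a model of the $k\times2k$ grid. Each middle edge is realized by a path that runs from $X$ along a whole main path into $Y$.

By (W3), $L[V(U)]$ contains a wall of radius at least $t\sqrt{b_0+1}$ whose bricks are all long. This contradicts Claim 1. ∎

We now set $\eta_0=(a+1)b_0+b_0^2K$ and $\eta=\eta_0+2b_0$.

**Claim 4.** *For every $b\le\eta$ there is a constant $\kappa(b)$ such that every closed subset of $Q$ with at most $b$ ports has at most $\kappa(b)$ nodes.*

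*Proof.* We use induction on $b$, with $\kappa(-1)=0$. Split the closed set into its components in $J$, which we call *parts*. A part is a single cluster, or it contains an active vertex and is connected in $L$.

If $b+2$ parts had the same ports, then their union would be a merge, because each path can be routed through its own part. So there are at most $2^b(b+2)$ parts.

A part $P$ with an active vertex is not a merge, so it is not well-linked. By Lemma 15 there are disjoint sets $S,T$ of ports with $|S|=|T|$, and a set $Z$ with $|Z|<|S|$ that meets all $S$–$T$ paths through $V(P)$. Here $Z$ consists of members of $S\cup T$ and active vertices of $P$.

Let $P_1$ be the union of the parts of $P\setminus Z$ that have a port in $S\setminus Z$, and let $P_2$ be the rest. Then $P_1$ has no port in $T\setminus Z$, and $P_2$ has no port in $S\setminus Z$. Both of these sets are larger than $Z\cap P$. So $P_1$ and $P_2$ are closed sets with fewer than $b$ ports, and $|P|\le b+2\kappa(b-1)$. ∎

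We finish the proof of the lemma. For large $\Lambda$, repeated use of Claim 2 gives sets
$$U_0\subseteq U_1\subseteq\dots\subseteq U_{a+1}\subseteq Q$$
such that $|N(U_i)|\le b_0$, $|U_0|>\kappa(\eta)+\eta_0$, and every cluster in $N(U_i)$ lies in $U_{i+1}$ for $i\le a$. To get $U_i$, we remove from $U_{i+1}$ the at most $b_0\eta$ neighbors of clusters in $N(U_{i+1})$, and then apply Claim 2.

Let $S$ be the set of active vertices in $U_0$. Let $T$ be the set of active vertices outside $U_a$ that are ports of clusters in $U_a\cup N(U_a)$. Consider $S$–$T$ paths in $L$ through these clusters.

Suppose that there are more than $\eta_0$ disjoint such paths. At most $(a+1)b_0$ of them contain a vertex of some $N(U_i)$ with $i\le a$. Among the others, $K$ paths first leave $U_0$ through the same cluster $X$ and first leave $U_a$ through the same cluster $Y$.

On each of them, take the segment strictly between the first visit to $Y$ and the last preceding visit to $X$. Since $X\in U_1$, this segment passes through a cluster of $U_{i+1}\setminus U_i$ for each $i=1,\dots,a-1$. This contradicts Claim 3 for $U_{a+1}$.

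By Lemma 15, a set $Z$ of at most $\eta_0$ active vertices therefore separates $S$ from $T$. Let $R$ consist of the active vertices reachable from $S$ without meeting $Z$, all clusters adjacent to them, and all clusters of $U_0$. Then $R$ is closed and $R\subseteq U_{a+1}$. Its ghost ports belong to vertices in $N(U_{a+1})$, and its other ports lie in $Z\cup N(U_0)$. So $R$ has at most $\eta$ ports. It contains $U_0\setminus Z$, which contradicts Claim 4. ∎

## 8 Putting the data structure together

**Lemma 17.** *There are constants $\varepsilon>0$ and $\Phi_0$ and a procedure, called a* round*, with the following properties. It receives a state of age $O(\log n)$ and at most $k$ exposed vertices. It runs in time $O(\Phi\log^2 n)$, preserves the invariants, keeps these vertices exposed, and does not increase $\Phi$. If $\Phi\ge\Phi_0$, then it decreases $\Phi$ by at least $\varepsilon\Phi$.*

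*Proof.* Let $m$ be the size of the front. We first forget every ghost port that occurs in at most $d$ front clusters, using one new parent per cluster. Call $v$ a *hub* if $\tilde v$ is still a port of some front cluster. There are at most $\eta m/d$ hubs. We find the root above each of them in time $O(\log^2 n)$.

Form the bipartite graph whose nodes are the active vertices, the hubs, and the front clusters that contain no hub. A cluster is adjacent to $v$ if it has a port $v$ or $\tilde v$. This graph is a minor of $\hat G$. *Mark* the hubs, the $k$ given vertices, and the active vertices that are ports of a cluster containing a hub. At most $(\eta+1)\eta m/d+k$ nodes are marked.

Apply Theorem 5, and discard the sets that contain a marked node. From each remaining set $U$, remove the active vertices that are adjacent to a cluster outside $U$. The result is a clean set with $\Omega(r)$ nodes and $O(r^{2/3})$ ports.

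We choose $r$ so large that Lemma 16 applies to these sets. We then choose $d$ and $\Phi_0$ so large that $\Omega(m)$ sets remain whenever $\Phi\ge\Phi_0$. We perform one move in each set. A move in one set does not change the graph $\Gamma$ of another, so Lemma 14 applies to all of them in turn.

Every vertex gets at most two new ancestors and one new recorded pivot. Every forget list grows by at most $d+1$. So (I4) holds for the new age. The given vertices lie in none of the sets, so they stay exposed. ∎

**Proof of Theorem 1.** Having a rooted model is expressible in $\mathsf{CMSO}_2$. By Lemma 9, it therefore suffices to treat a shield-invariant formula $\varphi$.

*Levels.* Choose a constant $c$ such that $c$ rounds reduce $\Phi$ to at most $\max(\Phi/3,\Phi_0)$. Let $\ell=\lceil\log n\rceil$ and $N_i=C\,2^i\ell^3$, for a large constant $C$. A state has *level $i$* if its age is at most $c(\ell-i)$ and $\Phi\le N_i$. The trivial state has level $\ell$.

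Given a state of level $i+1$, apply at most $2^{i+2}$ updates to it by Lemma 13. For large $C$, this leaves $\Phi\le3N_i$. Then $c$ rounds produce a state of level $i$. The total time is $O(2^i\log^5 n)$.

*Updates.* Let $G_\tau$ be the graph after $\tau$ updates. For every $i\le\ell$ and every multiple $\tau$ of $2^i$, we compute a state $S_i(\tau)$ of level $i$ for $G_\tau$.

The states $S_i(0)$ are computed at the initialization. Their sizes decrease geometrically, so this takes $O(n\log^2 n)$ time.

For $\tau>0$, we spread the computation of $S_i(\tau)$ evenly over the next $2^i$ updates, as in global rebuilding [Ove83]. The state $S_\ell(\tau)$ is the trivial state, built from the previous one and the list of updates. For $i<\ell$ we start from $S_{i+1}(\tau')$, where $\tau'$ is the largest multiple of $2^{i+1}$ that is at most $\max(0,\tau-2^{i+1})$. This state is already finished, and $\tau-\tau'<2^{i+2}$.

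Each level costs $O(\log^5 n)$ time per update, so an update takes $O(\log^6 n)$ time. A state of level $i$ and all states derived from it become obsolete within $O(2^i)$ updates, after which their memory is reused. Names and time stamps are counted from the last trivial state, so they have $O(\log n)$ bits.

*Queries.* Take the latest finished state of level 0, apply the missing update, and expose $z_1,\dots,z_k$. Then run rounds that keep these vertices exposed until $\Phi<\Phi_0$. This takes $O(\log^5 n)$ time. The types of the front clusters now give the type of $L$ with $z_1,\dots,z_k$ named.

Let $G^i$ be the spanning subgraph of $G$ consisting of the edges whose two arcs both lie in $L_i$. By (I3), $G^i$ arises from $G^{i-1}$ by deleting edges in the center of a shield of radius $w$. Indeed, suppressing the midpoints of degree 2 and deleting the other midpoints turns a shield in $L_{i-1}$ into a shield in $G^{i-1}$. Its compass avoids the exposed vertices.

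By shield-invariance, $\varphi$ has the same value on $G=G^0$ and on $G^m$. The type of $L$ determines this value. We return it and discard the temporary state. ∎

**Proof of Corollary 3.** The class $\mathcal C$ has finitely many excluded minors [RS04]. So "$G+uv\in\mathcal C$" is a $\mathsf{CMSO}_2$ formula $\varphi(u,v)$. A shield in $G$ whose compass avoids $u$ and $v$ is a shield in $G+uv$ with the same compass. By Lemma 9, $\varphi$ is shield-invariant. Querying it before every insertion proves the first part.

For the second part we delay insertions, following [EGIS96]. We store a subgraph that belongs to $\mathcal C$ and keep the other edges in a pool. New edges enter the pool. After every update, we move edges from the pool into the subgraph until the pool is empty or an edge is rejected. The graph is in $\mathcal C$ exactly when the pool is empty. Every inserted edge is moved at most once, and there is at most one rejection per update. ∎

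## 9 Conclusions

We have shown that the irrelevant vertex technique can be maintained in polylogarithmic worst-case time on surfaces with apices and vortices.

**Extensions.** Lemma 12 makes no reference to the data structure. It applies to any process that deletes buried edges, and may be useful when such deletions must later be undone out of order.

**Future directions.** The main question is whether Corollary 3 holds for every minor-closed class. Clique-sums can attach a non-planar piece to every brick of a wall, so that no large compass is planar. Hidden edges may then conceal the only nearby copies of such a piece, and our lifting lemma does not account for this.

There is also a gap between $O(\log^6 n)$ and the lower bound $\Omega(\log n)$ of [PD06]. Finally, our constants come from logical types and are very large. For $k$-disjoint paths on planar graphs it is natural to ask for update time $2^{\operatorname{poly}(k)}\operatorname{polylog} n$.

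## A Missing proofs

**Walls in surfaces.** Fix an embedding of a graph in a surface $\Sigma$. For a connected subgraph $F'$, let $\gamma(F')$ be the Euler genus of the surface obtained by capping its facial walks with discs. The function $\gamma$ is monotone, and its values on disjoint subgraphs sum to at most $\mathrm{eg}(\Sigma)$ [MT01]. By Euler's formula, at most $\mathrm{eg}(\Sigma)-\gamma(F')$ facial walks of $F'$ lie on faces that are not open discs.

*Proof of Lemma 7.* Embed the component of the wall $W$ in a surface of Euler genus at most $g$. All but $g$ of the subwalls have $\gamma=0$. By 3-connectivity, the bricks of such a subwall are its facial walks. The bricks of its concentric subwall of radius $t$ are then facial walks of $W$ as well.

All but $g$ facial walks of $W$ bound disc faces. So after discarding $g$ more subwalls, the bricks of each concentric subwall fill a closed disc. These discs are disjoint and contain the compasses. ∎

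*Proof of Lemma 8.* By (W1) we have $O_j\supseteq O_{j+1}\supseteq\dots\supseteq O_{w-1}$, and $C_i$ is disjoint from $O_{i+1}$. Fix a minimum-genus embedding of $O_j$. The chain has at least $g+2$ members, so $\gamma(O_i)=\gamma(O_{i+1})$ for some $i$.

Let $\Sigma$ be the surface obtained by capping $O_i$. All faces of $O_{i+1}$ in $\Sigma$ are discs, and $C_i$ lies in one of them. So $C_i$ bounds a closed disc $\Delta$ that avoids $O_{i+1}$. The bridge of $C_i$ in $O_i$ contains $O_{i+1}$, so it lies outside $\Delta$.

All other bridges of $C_i$ in $F$ belong to the compass. Consider its plane drawing. We copy the bridges drawn inside $C_i$ into $\Delta$. A bridge drawn outside $C_i$ does not cross the bridge containing $C_{i+1}$. So its attachments lie on a segment of $C_i$ between two consecutive attachments of that bridge. We copy these bridges into thin strips along their segments, just outside $\Delta$. Thus $\mathrm{eg}(F)\le\gamma(O_i)\le\mathrm{eg}(O_j)$. ∎

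**Rerouting models.** We follow the rerouting argument of [BST23]. It uses the combing theorem, which we state for walls.

**Theorem 18** ([GST23]). *For every $p$ there are $q$ and $s$ with the following property. Let $W$ be a wall with a planar compass in a graph $F$. Let $\Delta$ be the closed annulus between $C_{j-s}$ and $C_{j+s}$, and fix $q$ disjoint rails that cross it. Then any family of at most $p$ disjoint paths with no end in $\Delta$ can be replaced by disjoint paths with the same pairs of ends, which use only the old paths outside $\Delta$, and use only the rails between $C_{j-1}$ and $C_{j+1}$.*

*Proof of Lemma 9.* Let $(W,A)$ be a shield of large radius whose compass avoids the roots. We turn a rooted model into one that avoids the center.

Let $M$ be a minimal subgraph containing a model. Call a vertex of $M$ *special* if it is a root, lies in $A$, has degree other than 2, or is an end of an edge between branch sets. There are boundedly many special vertices, and deleting them from $M$ leaves a bounded number $p$ of disjoint paths. Let $q$ and $s$ be given by Theorem 18.

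By the pigeonhole principle, there is $j$, larger than any prescribed constant, such that the annulus $\Delta$ contains no special vertex and no end of these paths. Choose $q$ rails that cross the same side of the hexagon and are pairwise far apart. Reroute the paths in $F-A$ by Theorem 18.

Cut the new model at the first vertex on $C_j$ of each used rail, coming from outside. The inner part is drawn in the disc of $C_j$. It is attached to the rest only at the cut points and by edges to $A$. Suppressing its vertices that are neither special nor cut points gives a graph $M'$ of bounded size, drawn in a disc with the cut points on its boundary. There are finitely many such drawings.

If $j$ and the spacing of the rails are large, then we can trace any of these drawings in the part of $W$ between $C_j$ and $C_{\lceil j/2\rceil}$. This gives a model of $M'$ in which each cut point lies in its own branch set and every branch set contains a subwall of radius 1. Add to each branch set the compass of this subwall. By (W1) the branch sets remain disjoint, and each is now adjacent to every vertex of $A$.

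Together with the outer part, this gives a rooted model of $H$ that avoids the center. ∎
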